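\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\diff}{\mathrm{d}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\Hp}{{\mathbb H}}
\newcommand{\imag}{\mathrm{i}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\Pop}{{\mathbf P}}
\newcommand{\Ordo}{\mathrm{O}}
\newcommand{\va}{{\mathbf a}}
\newcommand{\vb}{{\mathbf b}}
\newcommand{\vc}{{\mathbf c}}
\newcommand{\vm}{{\mathbf m}}
\newcommand{\vn}{{\mathbf n}}
\newcommand{\vp}{{\mathbf p}}
\newcommand{\vr}{{\mathbf r}}
\newcommand{\vt}{{\mathbf t}}
\newcommand{\vw}{{\mathbf w}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\curl}{curl}
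\DeclareMathOperator{\dive}{div}

\begin{document}

\title{The $L^p$ norm of the Bergman projection for large $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the norm of the Bergman projection
\[
\Pop F(z)=\int_\D\frac{F(w)}{(1-z\bar w)^2}\,\diff A(w),\qquad z\in\D,
\]
on $L^p(\D)$ for all sufficiently large $p$, and hence for all exponents
sufficiently close to $1$. With $1/p+1/q=1$, it equals
\[
\Gamma(2/p)\,\Gamma(2/q).
\]
The value is the same for every convex domain other than the plane. This
proves a conjecture of Liu for the disk in the stated range. To our knowledge,
the norm was previously known only for $p=2$. The proof starts from the
inequality behind Hedenmalm's theorem on the asymptotic tail variance, which
plays the part of the case $p=\infty$. We correct that inequality by null
Lagrangians so that it becomes exact at finite $p$, and we absorb the resulting
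errors by a rigidity estimate.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Basic notation}
The unit disk is $\D$, and $\Hp:=\{z=x+\imag y:\,x>0\}$ is the \emph{right}
half-plane. If $w$ is a second complex variable, then $\xi:=\re w$. We put
\[
\diff A:=\frac{\diff x\diff y}{\pi},\qquad
\langle f,g\rangle:=\int f\bar g\,\diff A,\qquad
D:=-2\partial_z,\qquad \bar D:=-2\bar\partial_z.
\]
Thus $\bar DD=\Delta=\partial_x^2+\partial_y^2$, and
$\langle Df,g\rangle=-\langle f,\bar Dg\rangle$ in the absence of boundary
terms. From Section \ref{sec-model} on, integrals are over $\Hp$ and with
respect to $\diff A$ unless otherwise indicated. The distance $d(z,w)$ and the
balls $B(z,\varrho)$ refer to the hyperbolic metric $|\diff z|/x$, and
$\diff A_h:=x^{-2}\diff A$, $\Delta_h:=x^2\Delta$.

The exponents $p,q$ always satisfy $1/p+1/q=1$. The letter $K$ and the symbols
$\lesssim$, $\asymp$, $\Ordo(\cdot)$ involve absolute constants. In particular,
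these constants do not depend on $p$.

\subsection{The Bergman projection and the main result}
For a domain $\Omega\subset\C$, let $\Pop_\Omega$ be the orthogonal projection
of $L^2(\Omega)$ onto its holomorphic functions, and let $\|\Pop_\Omega\|_p$ be
its norm as an operator on $L^p(\Omega)$. By self-adjointness,
$\|\Pop_\Omega\|_p=\|\Pop_\Omega\|_q$. Put
\[
C_p:=\Gamma(2/p)\,\Gamma(2/q)=\frac{\pi(1-2/p)}{\sin(2\pi/p)}.
\]

\begin{thm}\label{thm-main}
There is an absolute constant $p_0$ such that for every $p\ge p_0$ and every
convex domain $\Omega\ne\C$,
\[
\|\Pop_\Omega\|_p=\|\Pop_\Omega\|_q=C_p.
\]
In particular, this holds for the unit disk.
\end{thm}

Section \ref{sec-red} reduces the theorem to an upper bound on the half-plane.
That bound occupies Sections \ref{sec-model}--\ref{sec-proof}.

\begin{rem}
One step of the argument uses compactness, so we obtain no numerical value for
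$p_0$. We do not determine the norm for $2<p<p_0$.
\end{rem}

\subsection{Comparison with earlier estimates}
Zhu \cite{Zhu} showed that $\|\Pop_\D\|_p$ is comparable to $1/\sin(\pi/p)$.
Dostani\'c \cite{Dos} obtained the upper bound $\pi/\sin(\pi/p)$ and
conjectured that the norm is $1/\sin(\pi/p)$. This is the norm of the Riesz
projection, by the theorem of Hollenbeck and Verbitsky \cite{HV}. Liu
\cite{Liu} disproved that conjecture by showing that
\begin{equation}\label{eq-Liu}
\|\Pop_\D\|_p\ge C_p,\qquad 1<p<\infty,
\end{equation}
and conjectured that equality holds; see also \cite{LPZ}. The recent proof of
Iwaniec's conjecture \cite{Iw} gives $\|\Pop_\Hp\|_p\le p-1$ for $p\ge2$, because
$\Pop_\Hp$ is a compression of the Beurling transform. Since
$C_p=\frac p2-1+\Ordo(1/p)$, both upper bounds are too large by a factor which
tends to $2$.

\subsection{Comparison with the tail variance theorem}
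Hedenmalm \cite{Hed1} proved that the means
\[
\int_0^{2\pi}\exp\bigg\{a\,\frac{r^4|\Pop_\D\mu(r\e^{\imag\theta})|^2}
{\log\frac1{1-r^2}}\bigg\}\diff\theta,\qquad 0<r<1,\quad |\mu|\le1,
\]
are uniformly bounded if $a<1$, but not if $a>1$. His extremal function is
singular at a single boundary point, and so are Liu's test functions. By
duality, his theorem is an entropy bound for the gradient of a positive
harmonic function $u$. In the half-plane, it comes down to Green's formula and
the inequality
\begin{equation}\label{eq-amgm}
|\nabla u|\le\frac12\bigg(\frac ux+\frac{x|\nabla u|^2}{u}\bigg).
\end{equation}
Equality holds everywhere only for Poisson kernels. We take this mechanism from
\cite{Hed1}; it accounts for the term $p/2$ in $C_p$.

An exact constant requires more. We attach to $H=\Pop_\Hp F$ an angle function,
which records the direction in which $H$ appears to have its singularity. We
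then add null Lagrangians depending on this angle, in the manner of the
classical field theory of the calculus of variations \cite{GH}. The resulting
inequality is exact to first order along the whole family of extremals, and
its errors are quadratic with coefficients that tend to zero as $p\to\infty$.
Finally, we bound these errors by the loss in \eqref{eq-amgm}. The rigidity
used in this step is related to that behind the strict bounds for the
asymptotic variance of Hedenmalm \cite{Hed2} and Ivrii \cite{Ivr}. The result
also has a precedent in the theorem of Carleson and Makarov \cite{CM} that a
single singularity determines the universal integral means spectrum for large
negative exponents.

\subsection{Application to duality and to the Beurling transform}
Let $A^p(\D)$ be the Bergman space. Its dual is $A^q(\D)$, with an equivalent
norm. Theorem \ref{thm-main} gives the exact constant of equivalence.

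\begin{cor}
Suppose that $\max\{p,q\}\ge p_0$. Then for $f\in A^p(\D)$,
\[
\|f\|_p\le C_p\sup\big\{|\langle f,g\rangle|:\,g\in A^q(\D),\ \|g\|_q\le1\big\},
\]
and $C_p$ cannot be lowered.
\end{cor}

Indeed, $\langle f,F\rangle=\langle f,\Pop_\D F\rangle$ gives the inequality.
Conversely, if $f=\Pop_\D F$, then the supremum is at most $\|F\|_p$.

The Beurling transform $\mathbf S$ of a function $\mu$ supported in $\Hp$
satisfies $\mathbf S\mu(-z)=-\Pop_\Hp\mu^*(z)$ for $z\in\Hp$, where
$\mu^*(w):=\mu(\bar w)$. This gives a second reformulation.

\begin{cor}
Suppose that $\max\{p,q\}\ge p_0$. If $\mu$ is supported in $\Hp$, then
$\|\mathbf S\mu\|_{L^p(\C\setminus\Hp)}\le C_p\|\mu\|_{L^p(\Hp)}$, and $C_p$
cannot be lowered.
\end{cor}

\section{Reduction to the half-plane}\label{sec-red}

\subsection{Convex domains}
The reduction works for all exponents.

\begin{prop}\label{prop-convex}
If $\Omega\ne\C$ is convex and $1<q<\infty$, then
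$\|\Pop_\Omega\|_q=\|\Pop_\Hp\|_q$.
\end{prop}

\begin{proof}
For a continuous real function $\psi$ on $\D$, put
\[
\mathrm N(\psi):=\sup|\langle\e^{\psi}\Pop_\D(\e^{-\psi}F),F^*\rangle|,
\]
where $F,F^*$ range over compactly supported functions in the unit balls of
$L^q(\D)$ and $L^p(\D)$. The functional $\mathrm N$ is lower semicontinuous under
locally uniform convergence. By the three lines theorem it is logarithmically
convex, as in \cite{SW}. If $\phi:\D\to\Omega$ is conformal, the transformation
rule for the Bergman kernel gives
$\|\Pop_\Omega\|_q=\mathrm N((\frac2q-1)\log|\phi'|)$.

As $\Omega$ is convex, $\re(1+z\phi''/\phi')>0$ (see \cite{Dur}). The Herglotz
formula then yields a probability measure $\nu$ on the unit circle with
\[
\log|\phi'(z)|=\log|\phi'(0)|+\int\log|1-az|^{-2}\,\diff\nu(a).
\]
For $|a|=1$, the function $(1-az)^{-2}$ is the derivative of a conformal map
onto a half-plane. Hence $\|\Pop_\Omega\|_q\le\|\Pop_\Hp\|_q$.

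Conversely, choose $z_0\in\partial\Omega$ with a unique supporting line. The
domains $j(\Omega-z_0)$ increase to a half-plane as $j\to\infty$, so their
Bergman kernels converge locally uniformly to that of the half-plane. Testing
on compactly supported functions gives the reverse inequality.
\end{proof}

In view of \eqref{eq-Liu}, it remains to prove that for large $p$,
\begin{equation}\label{eq-goal}
\|H\|_q\le C_p\|F\|_q,\qquad
H(z):=\Pop_\Hp F(z)=\int_\Hp\frac{F(w)}{(z+\bar w)^2}\,\diff A(w).
\end{equation}
We may assume that $F\in C_c^\infty(\Hp)$ and $H\not\equiv0$. Then $H$ is
holomorphic near $\bar\Hp$ and decays like $|z|^{-2}$ or faster.

\section{The model and its Lagrangian}\label{sec-model}

\subsection{The model}
From now on we write
\[
\tau:=2/p,\qquad \alpha:=1-\tau,\qquad \delta:=q-1,\qquad
C:=C_p=\frac{\pi\alpha}{\sin\pi\alpha},
\]
and \emph{we assume that $\tau$ is smaller than a suitable absolute constant}.
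Note that $2/q=2-\tau$, $\tau=2\delta/q$, and $C\tau=1+\Ordo(\tau)$. Let
\[
s(\theta):=\frac1{\cos\theta}\bigg\{
\frac{\e^{-\imag\alpha\theta}-\cos(\pi\alpha)\,\e^{\imag\alpha\theta}}{2\alpha}
+\frac{\imag\theta}{C}\,\e^{\imag\alpha\theta}\bigg\}.
\]
The expression in braces vanishes at $\theta=\pm\pi/2$. So $s$ is jointly
analytic in $(\theta,\tau)$ near $[-3,3]\times\{0\}$, and
\begin{equation}\label{eq-s}
s(-\theta)=\overline{s(\theta)},\qquad
s(\theta)=1+\tau+\imag\tau\theta+\Ordo(\tau^2).
\end{equation}
All coefficient functions of $\theta$ below are real-analytic on $[-3,3]$, and
$\Ordo$-estimates for them include their derivatives of each fixed order.
An identity between such functions on $|\theta|<\pi/2$ persists on $[-3,3]$.

Consider functions $v:\Hp\to\C$, $\vartheta:\Hp\to[-3,3]$ and
$\chi:\Hp\to[0,1]$. With $s=s(\vartheta)$, we define
\begin{equation}\label{eq-fields}
\begin{gathered}
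V:=|v|,\qquad g:=V^{q-2}v,\qquad u:=xsv,\qquad \Phi:=Cx\bar sg,\\
F_0:=C^{-1}\e^{-\imag\tau\vartheta}v,\qquad
G_0:=C\e^{-\imag\tau\vartheta}g,\qquad H_0:=Du+\chi F_0.
\end{gathered}
\end{equation}
Then $G_0=C^q|F_0|^{q-2}F_0$ and $F_0\bar G_0=C^q|F_0|^q=V^q$.

The \emph{model} is the choice $v=r^{-2/q}$, $\vartheta=\theta$, $\chi=1$, where
$z=r\e^{\imag\theta}$. In this case,
\[
u=\frac{z^{-\alpha}-\cos(\pi\alpha)\bar z^{-\alpha}}{2\alpha}
+\frac{\bar z^{-\alpha}}{2C}\log\frac z{\bar z},\qquad
\Phi=C\,\frac{z^{\alpha}-\cos(\pi\alpha)\bar z^{\alpha}}{2\alpha}
-\frac{\bar z^{\alpha}}{2}\log\frac z{\bar z},
\]
and $F_0=C^{-1}z^{-1}\bar z^{-\alpha}$. Differentiation gives
\begin{equation}\label{eq-model}
H_0=z^{-2/q},\qquad G_0=Cz^{-\tau},\qquad D\Phi=|H_0|^{q-2}H_0-G_0.
\end{equation}
Truncations of this model are test functions of the kind used in \cite{Liu}.

For general $(v,\vartheta)$, let $\vr:=(\cos\vartheta,\sin\vartheta)$ and
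$\vt:=(-\sin\vartheta,\cos\vartheta)$. The three vectors
\[
\va:=x\nabla\log V+\tfrac2q\cos\vartheta\,\vr,\qquad
\vb:=x\nabla\arg v,\qquad
\vc:=x\nabla\vartheta-\cos\vartheta\,\vt
\]
vanish for the model. Write $[(j_1,j_2)]:=-j_1+\imag j_2$, so that
$D\varphi=[\nabla\varphi]$. The quotient $H_0/v$ is affine in
$(\va,\vb,\vc,\chi)$, so \eqref{eq-model} shows that in general
\begin{equation}\label{eq-H0}
H_0/v=\e^{-\imag(2-\tau)\vartheta}+s[\va+\imag\vb]+s'[\vc]
-(1-\chi)C^{-1}\e^{-\imag\tau\vartheta}.
\end{equation}
On the set where $v=0$, we have $\nabla v=0$ almost everywhere. All densities
formed from $v$ are taken to be zero there.

\subsection{A lower bound for the Lagrangian}
We put
\begin{align*}
\mathcal L&:=\re\big\{\nabla u\cdot\nabla\bar\Phi+\chi F_0\overline{D\Phi}\big\}
+\big(\chi-\tfrac1p\big)V^q-\tfrac1q|H_0|^q,\\
X_0&:=V^{q-2}(|H_0|-V)^2+V^q|\vb|^2.
\end{align*}
The dot product is complex bilinear.

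\begin{prop}\label{prop-cal}
Let $\vartheta$ be Lipschitz with compact support. Let $v$ be locally Lipschitz,
with $(1+|z|)^2(V+x|\nabla v|)$ bounded and $x^2V^{q-2}|\nabla v|^2$ integrable.
Then
\[
\int\mathcal L\ge\frac16\int X_0
-K\tau\int V^q\big(|\va|^2+|\vc|^2+1-\chi\big).
\]
\end{prop}

\begin{proof}
\emph{Step 1: expansion.} Put $\vn:=x\nabla\log(xV)$,
$\vm:=(1-\delta,0)+\delta\vn$, $\vw:=x\nabla\vartheta$, and
$\lambda:=s'/s=\imag\tau+\Ordo(\tau^2)$. Then
\[
\nabla u=sv\,(\vn+\imag\vb+\lambda\vw),\qquad
\nabla\bar\Phi=Cs\bar g\,(\vm-\imag\vb+\lambda\vw).
\]
Call an expression \emph{minor} if it has the form $\vb\cdot Q_1+\tau Q_2$, where
$Q_1$ and $Q_2$ are polynomials in $(\vn,\vb,\vw)$ of degree at most $1$ and $2$,
respectively, whose coefficients are polynomials in $\chi$ and $\Ordo(1)$
functions of $\vartheta$. By \eqref{eq-s},
$Cs^2=C_1+2\imag\vartheta+\Ordo(\tau)$, where $C_1:=C(1+2\tau)$. Hence, modulo minor
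expressions,
\[
V^{-q}\re\nabla u\cdot\nabla\bar\Phi\equiv C_1(\vn\cdot\vm+|\vb|^2),\quad
V^{-q}\re F_0\overline{D\Phi}\equiv-1,\quad V^{-2}|H_0|^2\equiv|\vn|^2.
\]
We have $\vn\cdot\vm=(1-\delta)n_1+\delta|\vn|^2$ and
$C_1\delta=\frac12+\Ordo(\tau)$. The term with $n_1$ is removed by
\[
\mathcal N_0:=\frac{C_1(1-\delta)}q\,\partial_x(xV^q)
=C_1(1-\delta)\Big(n_1-\frac\delta q\Big)V^q.
\]
We obtain
\begin{equation}\label{eq-exp}
V^{-q}(\mathcal L-\mathcal N_0)=\Lambda(|H_0|/V)+C_1|\vb|^2+\mathcal Q,
\end{equation}
where $\mathcal Q$ is minor and
\[
\Lambda(t):=\tfrac12t^2-\tfrac1qt^q+\tfrac1q-\tfrac12\ge\tfrac16(t-1)^2,
\qquad t\ge0.
\]
(As $\Lambda'(t)=t-t^\delta$ and $\Lambda(1)=0$, it is enough to check the last
inequality for $q=\frac32$, where it is elementary.)

Let $\varsigma^2:=|\va|^2+|\vb|^2+|\vc|^2+1-\chi$. Expanding $\mathcal Q$ around
$\va=\vb=\vc=0$, $\chi=1$, we get
\[
\mathcal Q=c_0+\vp_1\cdot\va+\vp_2\cdot\vb+\vp_3\cdot\vc
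+\Ordo(|\vb|\varsigma+\tau\varsigma^2).
\]
The coefficients are functions of $\vartheta$, with
$c_0,\vp_1,\vp_3=\Ordo(\tau)$ and $\vp_2=\Ordo(1)$. We subtract
$\mathcal N_1:=\frac1q\dive(xV^q\vp_1(\vartheta))$. This removes $\vp_1\cdot\va$
and changes $c_0$ and $\vp_3$ by $\Ordo(\tau)$. We keep the same names for the new
coefficients.

\emph{Step 2: the model is stationary.} Let $\chi=1$. The difference between
$\nabla u\cdot\nabla\bar\Phi$ and $Du\,\overline{D\Phi}$ is a Jacobian. So for
compactly supported variations, $\mathcal L-\mathcal N_0-\mathcal N_1$ may be
replaced by
\[
\re H_0\overline{D\Phi}+\tfrac1qC^q|F_0|^q-\tfrac1q|H_0|^q.
\]
By \eqref{eq-model}, the first variation of its integral at the model is
\[
\re\big\{\langle H_0,D\dot\Phi\rangle-\langle D\dot u+\dot F_0,G_0\rangle
+\langle\dot F_0,G_0\rangle\big\}.
\]
This vanishes, because $H_0$ and $G_0$ are holomorphic. We vary $V$, $\arg v$
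and $\vartheta$ in turn. The first two terms on the right of \eqref{eq-exp}
vanish to second order at the model, where $V^q=r^{-2}$. We therefore find that
\[
c_0=0,\qquad \dive(xr^{-2}\vp_2)=0,\qquad
\dive(xr^{-2}\vp_3)=r^{-2}\vp_3\cdot(\cos\theta\,\vr+\sin\theta\,\vt).
\]
Write $\vp_k=\rho_k\vr+t_k\vt$. Then
$\dive(xr^{-2}\vp_k)=r^{-2}(t_k\cos\theta)'$. So $t_2\cos\theta$ is constant, which
forces $t_2=0$, and
\begin{equation}\label{eq-EL}
t_3'\cos\theta-2t_3\sin\theta=\rho_3\cos\theta.
\end{equation}
Moreover, $\mathcal L-\mathcal N_0$ is invariant under the reflection which
replaces $v(z)$ by $\overline{v(\bar z)}$ and $\vartheta(z)$ by
$-\vartheta(\bar z)$. This reflection reverses the sign of $\vr\cdot\vb$, so
$\rho_2$ is odd. Consequently,
\[
\beta(\theta):=-\frac1{\cos^2\theta}\int_{-\pi/2}^\theta\rho_2(t)\cos t\,\diff t
\]
is analytic on $[-3,3]$, and $\beta=\Ordo(1)$. By \eqref{eq-EL}, $t_3$ vanishes at
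$\pm\pi/2$. So $\mu:=-t_3/\cos\theta$ is analytic too, with $\mu=\Ordo(\tau)$ and
$\rho_3=3\mu\sin\theta-\mu'\cos\theta$.

\emph{Step 3: removal of the linear terms.} Put
\[
\mathcal N_2:=\curl(x\beta(\vartheta)V^q\vb),\qquad
\mathcal N_3:=\curl(x\mu(\vartheta)V^q\vc),
\]
where $\curl\mathbf j=\partial_xj_2-\partial_yj_1$. We also write
$\mathbf j\wedge\mathbf k=j_1k_2-j_2k_1$. Direct differentiation gives
$\curl(\vb/x)=0$ and
\[
x^2\curl(\vc/x)=-(\cos\vartheta\,\vr+\sin\vartheta\,\vt)\wedge\vc,\qquad
x\nabla\log(x^2V^q)=q\va-2\sin\vartheta\,\vt.
\]
It follows that
\[
V^{-q}\mathcal N_2=\vp_2\cdot\vb+(q\beta\va+\beta'\vc)\wedge\vb,\qquad
V^{-q}\mathcal N_3=\vp_3\cdot\vc+q\mu\,\va\wedge\vc.
\]
Thus
\[
V^{-q}\Big(\mathcal L-\sum_{k=0}^3\mathcal N_k\Big)
=\Lambda(|H_0|/V)+C_1|\vb|^2+\Ordo(|\vb|\varsigma+\tau\varsigma^2).
\]
Since $C_1\asymp1/\tau$, the term $\Ordo(|\vb|\varsigma)$ is at most
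$\frac12C_1|\vb|^2+K\tau\varsigma^2$ in modulus.

It remains to note that each $\mathcal N_k$ has integral zero. They are
divergences and Jacobians of locally Lipschitz functions, and the fluxes vanish
on $\partial\Hp$ and at infinity. In $\mathcal N_2$ we first write
$V^q\vb=x\im(\bar g\nabla v)$ and replace $g$ by
$g_\varrho:=(V^2+\varrho^2)^{(q-2)/2}v$. We then let $\varrho\to0$ by dominated
convergence.
\end{proof}

\section{The angle of a holomorphic function}

In this section, only the function $H$ of \eqref{eq-goal} is involved.

\subsection{A regular majorant}
Let
\[
k_\nu(z,w):=\bigg(\frac{4x\xi}{|z+\bar w|^2}\bigg)^\nu
=\Big(\cosh\frac{d(z,w)}2\Big)^{-2\nu}.
\]
Then $\Delta_hk_\nu=\nu(\nu-1)k_\nu-\nu^2k_{\nu+1}$. For $\nu>1$, the integral
$\int k_\nu\diff A_h$ is a finite constant, and $\int k_\nu\,\xi\,\diff A_h(w)$ is a
constant multiple of $x$. We define $M>0$ by
\[
M(z)^q:=\frac1x\int k_{5/4}(z,w)\,\xi|H(w)|^q\diff A_h(w).
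\]
By the sub-mean value property, the formula for $k_\nu$, and Fubini's theorem,
\begin{equation}\label{eq-M}
|H|\lesssim M,\qquad M(z)^q\le\e^{3d(z,w)}M(w)^q,\qquad \int M^q<\infty.
\end{equation}
We also have
\begin{equation}\label{eq-A1}
\int k_{3/2}(z,w)\,\xi M(w)^q\diff A_h(w)\lesssim xM(z)^q.
\end{equation}
Indeed, $U:=xM^q$ and $x\nabla U$ are bounded, and $\Delta_hU\le\frac5{16}U$.
Integrating against $k_{3/2}$ gives
$\frac7{16}\int k_{3/2}U\diff A_h\le\frac94\int k_{5/2}U\diff A_h$. The last integral
is $\lesssim U(z)$, because $U(w)\le\e^{5d(z,w)/4}U(z)$.

Fix a maximal $1$-separated set $\{z_j\}$ in the hyperbolic metric. We put
$x_j:=\re z_j$ and $m_j:=x_j^2M(z_j)^q$. Then $\sum m_j<\infty$.

\subsection{The distance to the model}
Where $H\ne0$, we put
\[
\zeta:=-1-qx\frac{H'}{H},\qquad S:=x^2\frac{(H^{-q/2})''}{H^{-q/2}},\qquad
T:=\min\big\{1,\,\big||\zeta|-1\big|+|S|\big\}.
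\]
We set $T:=1$ at the zeros of $H$, so that $T$ is continuous. For
$H=z^{-2/q}$ we have $\zeta=\e^{-2\imag\theta}$ and $T=0$. In general,
\begin{equation}\label{eq-zeta}
x\bar\partial\zeta=\tfrac12(1+\zeta),\qquad
x\partial\zeta=-\tfrac12\zeta(1+\zeta)+2S.
\end{equation}
Suppose that $T\le\frac12$ on an open set, and that
$\zeta=|\zeta|\e^{-2\imag\vartheta}$ there with $\vartheta$ continuous. Then
\eqref{eq-zeta} gives
\begin{equation}\label{eq-c}
\vc=x\nabla\vartheta-\cos\vartheta\,\vt=\Ordo(T).
\end{equation}
The coefficients in Section \ref{sec-model} are not $\pi$-periodic in
$\vartheta$. We therefore need a bounded branch of this angle on most of $\Hp$.

\begin{lem}\label{lem-angle}
There are absolute constants $\eta,\eta'\in(0,\frac12)$ and $L\ge3$ with the
following property. Let $J_1$ be the set of indices $j$ for which
\[
\sup_{B(z_j,1)}T\ge\eta\quad\text{and}\quad\sup_{B(z_j,L)}|H|\ge\eta'M(z_j).
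\]
For each $\varepsilon>0$ there are a set of indices $J$ and compactly supported
Lipschitz functions $\chi:\Hp\to[0,1]$ and
$\vartheta:\Hp\to[-\frac{2\pi}3,\frac{2\pi}3]$ such that:

\noindent{\rm(a)} $x|\nabla\chi|+x|\nabla\vartheta|\lesssim1$, and on the support of
$\chi$ we have $T<\eta$ and $M\lesssim|H|$.

\noindent{\rm(b)} If $j\in J$, then $\chi=1$ and
$\zeta=|\zeta|\e^{-2\imag\vartheta}$ on $B(z_j,3)$.

\noindent{\rm(c)} $\sum_{j\notin J}m_j\lesssim\varepsilon+\sum_{j\in J_1}m_j$.
\end{lem}

\begin{proof}
\emph{Step 1: the exceptional set.} Fix a small $\eta\le\frac1{48}$, and put
$Z:=\{T\ge\eta\}$. The function $W:=x|H|^q$ satisfies
$\Delta_hW=W(|\zeta|^2-1)$. Testing with a cutoff function shows that
$\int_{B(z,1)}W|\zeta|^2\diff A_h\lesssim\sup_{B(z,2)}W$. Testing with $k_{5/4}$ gives
\[
\tfrac5{16}\int k_{5/4}W\diff A_h=\tfrac{25}{16}\int k_{9/4}W\diff A_h
+\int k_{5/4}W(|\zeta|^2-1)\diff A_h.
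\]
Choose $L_0\ge1$ so that $k_1\le\frac1{25}$ for $d\ge L_0$. Off $Z$ we have
$|\zeta|^2-1\le\frac1{16}$. Absorbing these two parts on the left, we obtain
\begin{equation}\label{eq-Mbound}
M(z)^q\lesssim\sup_{B(z,L_0)}|H|^q
+\frac1x\int_Zk_{5/4}(z,\cdot)\,W|\zeta|^2\diff A_h.
\end{equation}
Let $L:=2L_0+1$, let $J_0$ be the set of $j$ for which $B(z_j,1)$ meets $Z$, and
put
\[
h_j:=\sup_{B(z_j,L)}|H|,\quad
\tilde M(z)^q:=\frac1x\sum_{j\in J_0}k_{5/4}(z,z_j)\,x_jh_j^q,\quad
\Sigma:=\sum_{j\in J_0}x_j^2h_j^q.
\]
Then $\int\tilde M^q\lesssim\Sigma<\infty$. The last term in \eqref{eq-Mbound} is
$\lesssim\tilde M(z)^q$. The supremum is $\lesssim\tilde M(z)^q$ if $B(z,L_0)$ meets
$Z$. Otherwise it is $\lesssim|H(z)|^q$, since $xH'/H$ is bounded off $Z$. Hence,
for a large absolute constant $K_1$,
\[
M\lesssim\tilde M\quad\text{on}\quad Z\cup\{M\ge K_1|H|\}.
\]
Both $M$ and $\tilde M$ vary by bounded factors on balls of bounded radius. In
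particular, $\sum_{J_0}m_j\lesssim\Sigma$. On the other hand,
$\Sigma\le K\sum_{J_1}m_j+\eta'\sum_{J_0}m_j$. For small $\eta'$, we conclude that
$\Sigma\lesssim\sum_{J_1}m_j$.

Let $Z_1$ be the union of $Z$, the set $\{M\ge K_1|H|\}$, and the complement of a
relatively compact open subset of $\Hp$. If that open subset is large enough,
\begin{equation}\label{eq-Z1}
\sum_{j:\,d(z_j,Z_1)\le1}m_j\lesssim\varepsilon+\sum_{j\in J_1}m_j.
\end{equation}

\emph{Step 2: the branch.} Call a point outside $Z_1$ \emph{flat} if
$\re\zeta\le-\frac12|\zeta|$, that is, if the angle lies in
$[\frac\pi3,\frac{2\pi}3]$ modulo $\pi$. By \eqref{eq-c}, any branch $\vartheta_0$ of
the angle satisfies
\[
-x\partial_x\vartheta_0=\sin\vartheta_0\cos\vartheta_0+\Ordo(\eta).
\]
So, for small $\eta$, a flat point stays flat when it moves horizontally towards
$\partial\Hp$, as long as it avoids $Z_1$.

Let $\Omega_0$ be the set of those $z$ for which there is a non-flat point
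$z'\in z+[0,\infty)$ with $[z,z']\cap Z_1=\emptyset$. This set is open and
relatively compact. For $z\in\Omega_0$, take the branch with
$|\vartheta_0(z')|<\pi/3$ and continue it along the segment to $z$. By the
preceding paragraph, the result does not depend on $z'$, and
$|\vartheta_0|\le2\pi/3$. It is continuous, because the same horizontal
displacement works for all points near $z$. With $Z_2:=\Hp\setminus\Omega_0$, we
define
\[
\chi:=\min\{1,(d(\cdot,Z_2)-1)_+\},\qquad \vartheta:=\chi\vartheta_0,\qquad
J:=\{j:\,d(z_j,Z_2)\ge5\}.
\]
Then (a) and (b) hold.

For $z\in Z_2$, let $z'$ be the first point of $Z_1$ on $z+[0,\infty)$. All points
of $[z,z')$ are flat. At a flat point,
$|x\partial_x\log|H|^q|=|\re(1+\zeta)|\le\frac23$ and $M\asymp|H|$. Therefore
$M(z)^q\lesssim(x'/x)^{2/3}M(z')^q$, where $x'=\re z'$. It follows that for every $z$
within distance $6$ of $Z_2$, there is an index $j$ with $d(z_j,Z_1)\le1$ such
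that
\[
|z-z_j|\lesssim x_j,\qquad M(z)^q\lesssim(x_j/x)^{2/3}M(z_j)^q.
\]
For fixed $j$, the integral of this bound over $|z-z_j|\lesssim x_j$ is
$\lesssim m_j$. Now (c) follows from \eqref{eq-Z1}.
\end{proof}

We fix $\varepsilon$ and the corresponding $\chi$, $\vartheta$, $J$.

\section{The potential and the remainder}

\subsection{The potential}
Let $\sigma:=\chi\e^{-\imag\tau\vartheta}/(Cs(\vartheta))$. This is a compactly
supported Lipschitz function with $\sigma=\Ordo(\tau)$. By Hardy's inequality
$\|\varphi/x\|_2\le2\|\nabla\varphi\|_2$ and the Lax--Milgram theorem, there is a
function $u$ in the homogeneous Sobolev space $\dot H^1_0(\Hp)$ such that
\begin{equation}\label{eq-weak}
\langle Du+\sigma u/x,D\varphi\rangle=\langle F-\sigma u/x,\varphi/x\rangle,
\qquad\varphi\in\dot H_0^1(\Hp).
\end{equation}
We put $v:=u/(xs(\vartheta))$ and use the notation \eqref{eq-fields}, so that
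$\sigma u/x=\chi F_0$. With
\[
f:=F-\chi F_0,
\]
equation \eqref{eq-weak} reads $\bar DH_0=-f/x$. Equivalently,
$-\Delta u=f/x+\bar D(\chi F_0)$.

The right-hand side has compact support. By elliptic regularity, $u$ is $C^1$,
and it is the Green potential of a bounded function of compact support. Hence
$v$ is locally Lipschitz, and $(1+|z|)^2(V+x|\nabla v|)$ is bounded.

We claim that $x^2V^{q-2}|\nabla v|^2$ is integrable, and that
\begin{equation}\label{eq-test}
\re\langle f,\Phi/x\rangle
=\int\re\big\{\nabla u\cdot\nabla\bar\Phi+\chi F_0\overline{D\Phi}\big\}.
\end{equation}
To see this, take $\varphi=Cx\bar sg_\varrho$ in \eqref{eq-weak}, with $g_\varrho$ as
in the proof of Proposition \ref{prop-cal}. Write
$\kappa:=(V^2+\varrho^2)^{(q-2)/2}$. The leading term of the integrand is
\[
x^2\kappa\re\Big\{Cs^2\big(\gamma|\nabla V|^2+V^2|\nabla\arg v|^2
+\imag(\gamma-1)V\nabla V\cdot\nabla\arg v\big)\Big\},
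\]
where $\delta\le\gamma\le1$. Since $\re Cs^2\asymp1/\delta$ and
$\im Cs^2=\Ordo(1)$, this is $\gtrsim x^2\kappa|\nabla v|^2$. The other terms are
bounded by a constant, depending on $p$, times $\kappa V(V+x|\nabla v|)$. So
$\int x^2\kappa|\nabla v|^2$ stays bounded as $\varrho\to0$, and both claims follow.
In particular, Proposition \ref{prop-cal} applies.

\subsection{The remainder}
Let $R:=H-H_0$, so that $\bar DR=f/x$. The Green potential $\mathbf G$ of $\Hp$
satisfies
\[
D\mathbf G\varphi(z)=\frac12\int\Big(\frac1{z-w}-\frac1{z+\bar w}\Big)
\varphi(w)\,\diff A(w).
\]
Integration by parts gives $D\mathbf G(\bar D\varphi)+\varphi=\Pop_\Hp\varphi$ for
compactly supported $\varphi$. Therefore $R=\Pop_\Hp f-D\mathbf G(f/x)$, that is,
\[
R(z)=\int\mathcal K(z,w)f(w)\,\diff A(w),\qquad
\mathcal K(z,w):=\frac{-2\xi}{(z+\bar w)^2(z-w)}.
\]
We put $R_+(z):=\int|\mathcal K(z,w)f(w)|\diff A(w)$. We also need the function
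\[
\rho(z):=\int\frac{w+\bar z}{8\xi}\big\{\log(1-k_1)+k_1\big\}f(w)\,\diff A(w),
\qquad k_1=k_1(z,w).
\]
Here $1-k_1=|z-w|^2/|z+\bar w|^2$. Differentiation, and the inequality
$|\log(1-t)+t|\le t^2(1-t)^{-1/2}$, show that
\begin{equation}\label{eq-rho}
D\rho=xR,\qquad|\rho|\le x^2R_+.
\end{equation}

The size of $f$ and $R$ is measured by
\[
\Upsilon(\varphi):=\min\{M^{q-2}|\varphi|^2,\,|\varphi|^q\}.
\]

\begin{lem}\label{lem-K}
We have $\int\Upsilon(R_+)\lesssim\int\Upsilon(f)$.
\end{lem}

\begin{proof}
We split $f$ according to whether $|f|\le M$. It is then enough to show that the
kernel $|\mathcal K|$ is uniformly bounded on $L^2(M^{q-2}\diff A)$ and on $L^q$.
Let $k:=\frac14k_{3/2}(1-k_1)^{-1/2}$. Then
\[
|\mathcal K|\,\diff A(w)=(\xi/x)^{3/2}k\,\diff A_h(w),\qquad
|\mathcal K|\,\diff A(z)=(x/\xi)^{1/2}k\,\diff A_h(z).
\]
The singularity of $k$ on the diagonal is integrable, and it is harmless by
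\eqref{eq-M}. H\"older's inequality and \eqref{eq-A1} give
\[
\int k\,\xi M\diff A_h(w)\le\Big(\int k\,\xi M^q\diff A_h\Big)^{1/q}
\Big(\int k\,\xi\,\diff A_h\Big)^{1/p}\lesssim xM(z).
\]
By \eqref{eq-M} we also have $\int kM^\delta\diff A_h(z)\lesssim M(w)^\delta$. Thus
\[
\int|\mathcal K|\,\xi^{-1/2}M\,\diff A(w)\lesssim x^{-1/2}M(z),\quad
\int|\mathcal K|\,x^{-1/2}M^\delta\diff A(z)\lesssim\xi^{-1/2}M(w)^\delta.
\]
This is Schur's test on $L^2(M^{q-2}\diff A)$. In the same way,
$\int|\mathcal K|\xi^{-1/2}\diff A(w)\lesssim x^{-1/2}$ and
$\int|\mathcal K|x^{-\delta/2}\diff A(z)\lesssim\xi^{-\delta/2}$, which is Schur's test on
$L^q$.
\end{proof}

\section{Rigidity}

\subsection{Local estimates}
We put
\[
X:=X_0+\Upsilon(R),\qquad v_H:=\e^{\imag(2-\tau)\vartheta}H.
\]
For the model, $v_H=v$. We shall show that $X$ controls both $T$ and $v-v_H$.
First, note that
\begin{equation}\label{eq-V}
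V^q\lesssim M^q+X.
\end{equation}
Indeed, if $V\ge4|H|+M$, then $|H_0|\le V/2$ or $|R|\ge V/4$.

For an index $j$, write $B_\varrho:=B(z_j,\varrho)$ and
\[
e_j^2:=\frac1{m_j}\int_{B_{L+1}}X,\qquad T_j(\varrho):=\sup_{B_\varrho}T.
\]
In this subsection we translate, dilate and multiply by a constant so that
$z_j=1$ and $M(z_j)=1$. If $e_j\le1$, then \eqref{eq-V} and the Cauchy--Schwarz
inequality give
\begin{equation}\label{eq-L1}
\int_{B_{L+1}}V^q\lesssim1,\qquad
\int_{B_{L+1}}\big(|R|+\big||H|-V\big|+V|\vb|\big)\lesssim e_j.
\end{equation}
We also have the pointwise relations
\begin{equation}\label{eq-grad}
D(xv)=H_0/s+\Ordo(\tau V),\qquad
\frac{\bar v}{V}D(xv)=D(xV)+\imag V[\vb].
\end{equation}
The second one implies that $|\nabla(xv)|\lesssim|D(xv)|+V|\vb|$. So $v$ is bounded in
$W^{1,1}(B_{L+1})$ when $e_j\le1$.

\begin{lem}\label{lem-qual}
For each $\gamma\in(0,1)$ there is a number $c(\gamma)\in(0,\gamma)$ with the
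following property. If $\tau,e_j<c(\gamma)$ and $\sup_{B_L}|H|\ge\gamma$, then
\[
T_j(3)<\gamma,\qquad\int_{B_3}|v-H/\zeta|<\gamma.
\]
\end{lem}

\begin{proof}
Suppose not, and take a sequence of counterexamples with $\tau,e_j\to0$. Along a
subsequence, $H$ tends to a holomorphic function $H_\infty\not\equiv0$ locally
uniformly in $B_{L+1}$, and $v\to v_\infty$ in $L^1$ and almost everywhere. By
\eqref{eq-L1}, $|v_\infty|=|H_\infty|$. By \eqref{eq-L1} and \eqref{eq-grad}, the
functions $D(xV)$ converge to $H_\infty\bar v_\infty/|v_\infty|$ in
$L^1_{\mathrm{loc}}$.

Let $\zeta_\infty:=-1-xH_\infty'/H_\infty$. Then
$D(x|H_\infty|)=|H_\infty|\zeta_\infty$. Comparing the two expressions, we get
$|\zeta_\infty|=1$ and $v_\infty=H_\infty/\zeta_\infty$ almost everywhere. In
particular, $H_\infty$ has no zeros. Applying $\partial$ to $|\zeta_\infty|^2=1$ and
using \eqref{eq-zeta}, we see that the limit of $S$ vanishes. Thus $T\to0$ and
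$H/\zeta\to v_\infty$ uniformly on $B_3$, a contradiction.
\end{proof}

\begin{lem}\label{lem-quant}
There is an absolute constant $c_1>0$ such that if $j\in J$ and $\tau,e_j<c_1$,
then
\[
T_j(1)\lesssim e_j+(\tau+T_j(3))\,T_j(3),\qquad
\|v-v_H\|_{L^2(B_3)}\lesssim e_j+T_j(3).
\]
\end{lem}

\begin{proof}
We work on $B_3$, where $|H|\asymp1$. Put $t:=T_j(3)$. By Lemma \ref{lem-qual}, we
can make $t$ as small as we wish by the choice of $c_1$.

We first fit a copy of the model. With $\theta_0:=\vartheta(1)$, put
\[
\ell(z):=1+\e^{-\imag\theta_0}(z-1)\cos\theta_0,\qquad
\theta:=\theta_0+\arg\ell.
\]
Since $\re(\e^{\imag\theta_0}\ell)=x\cos\theta_0$, we have
$x\ell'/\ell=\e^{-\imag\theta}\cos\theta$. In particular, $|\ell|\asymp1$. Let
\[
H_*:=H(1)\ell^{-2/q},\qquad v_*:=\e^{\imag(2-\tau)\theta}H_*.
\]
The pair $(v_*,\theta)$ has $\va=\vb=\vc=0$, and $\arg v_*$ is constant. By
\eqref{eq-c} and Gronwall's lemma, $\vartheta-\theta$ and its gradient are
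$\Ordo(t)$. So $|\theta|\le3$ and $\zeta=\e^{-2\imag\theta}+\Ordo(t)$. It follows that
\[
H=H_*(1+h),\qquad |h|+|h'|\lesssim t,\qquad v_H=v_*+\Ordo(t),
\]
where $h$ is holomorphic.

Put $\psi:=v/v_*$. Let $\mathfrak e$ stand for nonnegative functions with
$\|\mathfrak e\|_1\lesssim e_j+\tau t$. In the formula
\[
H_0=s(\vartheta)D(xv)+\big(xD(s(\vartheta))+C^{-1}\e^{-\imag\tau\vartheta}\big)v
\]
we may replace $\vartheta$ by $\theta$ at the cost of an error
$\Ordo(\mathfrak e)$, by \eqref{eq-s}. Using \eqref{eq-H0} for $(v_*,\theta)$, together
with \eqref{eq-L1}, we obtain
\begin{gather}
1+h=\psi+xs(\theta)\e^{\imag(2-\tau)\theta}D\psi+\Ordo(\mathfrak e),
\label{eq-p1}\\
|\psi|=|1+h|+\Ordo(\mathfrak e),\qquad
|\psi|\nabla\arg\psi=\Ordo(\mathfrak e).\label{eq-p2}
\end{gather}
Hence $|\nabla\psi|\lesssim|\psi-1|+t+\mathfrak e$. The Sobolev embedding
$W^{1,1}\subset L^2$ then gives
\begin{equation}\label{eq-sob}
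n:=\|\psi-1\|_2\lesssim\|\psi-1\|_1+t+e_j.
\end{equation}
As $v_*=H/\zeta+\Ordo(t+\tau)$, Lemma \ref{lem-qual} shows that $n$ is also as small
as we wish.

Let $e':=e_j+\tau(t+n)+t^2+n^2$. We have $|\psi|=\re\psi+\Ordo(|\psi-1|^2)$, and
\[
\nabla\im\psi=|\psi|\nabla\arg\psi
+\Ordo\big(\min\{1,|\psi-1|\}\,|\nabla\psi|\big).
\]
So \eqref{eq-p2} and Poincar\'e's inequality yield a real constant $b$ with
\[
\|\psi-1-\re h-\imag b\|_1\lesssim e'.
\]
In \eqref{eq-p1} we may replace $s(\theta)\e^{\imag(2-\tau)\theta}$ by
$\e^{2\imag\theta}$, with an error $\Ordo(e')$ in $L^1$. Since $D\re h=-h'$, it follows
that
\[
\bigg|\int\big\{\imag(\im h-b)+x\e^{2\imag\theta}h'\big\}\varphi\bigg|
\lesssim e'\|\varphi\|_{C^1},\qquad\varphi\in C^1_c(B_3).
\]
The imaginary part gives $|b|\lesssim t+e'$. By \eqref{eq-sob}, $n\lesssim t+e'$, and
since $n$ and $\tau$ are small, $n\lesssim t+e_j$. This proves the second
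assertion, and it shows that $e'\lesssim e_j+\tau t+t^2$.

The real part of the expression in braces is $x|\ell|^{-2}$ times the harmonic
function $\re(\e^{2\imag\theta_0}\ell^2h')$. By the mean value property, this harmonic
function and its gradient are $\Ordo(e')$ on $B_1$. So on $B_1$,
\[
|\zeta|-1=-qx\re(\e^{2\imag\theta}h')+\Ordo(t^2)=\Ordo(e'),\qquad
S=-\frac{qx^2}{2\ell^2}(\ell^2h')'+\Ordo(t^2)=\Ordo(e').
\]
This is the first assertion.
\end{proof}

\subsection{The global estimate}
Let $\mathcal G:=\bigcup_{j\in J}B(z_j,1)$. We put
\[
E:=\min\Big\{1,\,T+\frac{|v-v_H|}{|H|}\Big\}\quad\text{on }\mathcal G,\qquad
E:=1\quad\text{off }\mathcal G,
\]
and
\[
N:=M+V,\qquad\mathcal E:=\int N^qE^2<\infty.
\]
On the set $\{E<\frac12\}$ we have $\chi=1$ and $V\asymp|H|\asymp M\asymp N$.

\begin{prop}\label{prop-rigid}
We have $\mathcal E\lesssim\varepsilon+\int X$.
\end{prop}

\begin{proof}
Write $\mathcal X:=\varepsilon+\int X$. By bounded overlap,
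$\sum m_je_j^2\lesssim\mathcal X$. Lemma \ref{lem-qual}, with
$\gamma=\frac12\min\{\eta,\eta'\}$, shows that $e_j\gtrsim1$ for $j\in J_1$. So Lemma
\ref{lem-angle}(c) gives
\begin{equation}\label{eq-bad}
\sum_{j\notin J}m_j\lesssim\mathcal X.
\end{equation}

Let $j\in J$, let $\gamma<c_1$ be small, and assume that $\tau<c(\gamma)$. If
$e_j\ge c(\gamma)$, then $T_j(1)\le e_j/c(\gamma)$. Otherwise both lemmata apply. In
either case,
\[
T_j(1)\le\frac{K}{c(\gamma)}\,e_j+K\gamma\,T_j(3).
\]
By covering and \eqref{eq-M},
$\sum m_jT_j(3)^2\lesssim\sum m_jT_j(1)^2<\infty$, where the sums are over all
indices. We square, multiply by $m_j$, sum over $J$, and add \eqref{eq-bad}. If
$\gamma$ is a small enough absolute constant, the term with $T_j(3)$ is absorbed.
We obtain $\sum m_jT_j(3)^2\lesssim\mathcal X$.

Finally, for $j\in J$,
\[
\int_{B(z_j,1)}N^qE^2\lesssim m_j\big(e_j^2+T_j(3)^2\big).
\]
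If $e_j\ge c_1$, this follows from \eqref{eq-V}. If $e_j<c_1$, it follows from Lemma
\ref{lem-quant}, because $N^qE^2\lesssim M^qT^2+M^{q-2}|v-v_H|^2$ on $\mathcal G$. The
integral over the complement of $\mathcal G$ is $\lesssim\mathcal X$ by \eqref{eq-V}
and \eqref{eq-bad}.
\end{proof}

\section{The proof of the main theorem}\label{sec-proof}

\subsection{The gain from convexity}
Consider the nonnegative function
\[
Y:=\tfrac1qC^q\big(|F|^q-|F_0|^q\big)-\re(F-F_0)\bar G_0,
\]
and the small parameter $\omega:=1/\log(1/\delta)$.

\begin{lem}\label{lem-Y}
We have $\int\Upsilon(f)+\int\Upsilon(R_+)\lesssim\omega\big(\mathcal E+\int Y\big)$.
\end{lem}

\begin{proof}
Let $a:=|F-F_0|$. The Hessian of $|F|^q/q$ is at least $\delta|F|^{q-2}$, and
$C^q\delta\gtrsim1$. So Taylor's formula gives
\[
Y\gtrsim a^2\int_0^1(1-t)(|F_0|+ta)^{q-2}\diff t,\qquad |F_0|\le3\delta V.
\]
If $a\le\sqrt\delta\,V$, then $Y\gtrsim\delta^{-1/4}V^{q-2}a^2$. If $a>\sqrt\delta\,V$,
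then
\[
Y\gtrsim a^q\int_0^{1/2}(3\sqrt\delta+t)^{\delta-1}\diff t\gtrsim a^q/\omega.
\]
Where $E<\frac12$, we have $|f|=a$ and $V\asymp M$, so $\Upsilon(f)\lesssim\omega Y$.
Elsewhere, $|f|^q\lesssim\omega Y+\sqrt\delta\,V^q\lesssim\omega(Y+N^qE^2)$. The bound
for $R_+$ follows from Lemma \ref{lem-K}.
\end{proof}

\subsection{The estimate of the norm}

\begin{proof}[Proof of Theorem \ref{thm-main}]
We have to prove \eqref{eq-goal}. Let $H^*:=|H|^{q-2}H$. By the definition of $Y$
and by convexity,
\[
\tfrac1qC^q|F|^q=Y+\big(\chi-\tfrac1p\big)V^q+\re f\bar G_0,\qquad
\tfrac1q|H|^q\le\tfrac1q|H_0|^q+\re R\overline{H^*}.
\]
Now $G_0-\Phi/x=\varkappa(\vartheta)g$, where
$\varkappa(\theta):=C(\e^{-\imag\tau\theta}-\overline{s(\theta)})$ is $\Ordo(1)$ by
\eqref{eq-s}. Using \eqref{eq-test}, we get
\begin{equation}\label{eq-main}
\tfrac1q\big(C^q\|F\|_q^q-\|H\|_q^q\big)\ge\int Y+\int\mathcal L
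+\re\big\{\langle f,\varkappa g\rangle-\langle R,H^*\rangle\big\}.
\end{equation}
Put $I:=\int(Y+X_0)<\infty$. By Proposition \ref{prop-rigid} and Lemma
\ref{lem-Y}, $\mathcal E\lesssim\varepsilon+I+\omega\mathcal E$. As $\omega$ is small,
\begin{equation}\label{eq-small}
\mathcal E\lesssim I+\varepsilon,\qquad
\int\Upsilon(f)+\int\Upsilon(R_+)\lesssim\omega(I+\varepsilon).
\end{equation}

\emph{The Lagrangian.} We claim that
\[
V^q\big(|\va|^2+|\vc|^2+1-\chi\big)\lesssim X+N^qE^2.
\]
By \eqref{eq-H0}, we always have $|\va|\lesssim1+|H_0|/V+|\vb|$, and $|\vc|\lesssim1$.
This proves the claim where $E\ge\frac12$, and also where $E<\frac12$ and $|R|>M$.
At the remaining points, $\chi=1$ and $\vc=\Ordo(T)$, and \eqref{eq-H0} gives
\[
|\va|\lesssim\frac{|R|+|v-v_H|}{V}+|\vb|+T.
\]
So the claim holds there too. By Proposition \ref{prop-cal} and \eqref{eq-small},
\begin{equation}\label{eq-Lbound}
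\int\mathcal L\ge\frac16\int X_0-K\tau(I+\varepsilon).
\end{equation}

\emph{The last term in \eqref{eq-main}.} Put
$g_H:=|v_H|^{q-2}v_H=\e^{\imag(2-\tau)\vartheta}H^*$, and consider the compactly
supported Lipschitz functions
\[
\Psi:=-x\chi\varkappa(\vartheta)g_H,\qquad
Q:=2C\tau\,\chi\cos\vartheta\,\e^{-\imag(1+\tau)\vartheta}g_H/x.
\]
Since $\bar DR=f/x$ and $D\rho=xR$, we have
$\langle R,D\Psi\rangle=\langle f,\chi\varkappa g_H\rangle$ and
$\langle R,xQ\rangle=-\langle\rho,\bar DQ\rangle$. Therefore
\begin{equation}\label{eq-split}
\langle f,\varkappa g\rangle-\langle R,H^*\rangle
=\langle f,\varkappa(g-\chi g_H)\rangle-\langle R,H^*-D\Psi-xQ\rangle
+\langle\rho,\bar DQ\rangle.
\end{equation}
For the model, $\Psi=\Phi-xG_0$ and $Q=-2G_0'$. So by \eqref{eq-model}, both
$H^*-D\Psi-xQ$ and $x^2\bar DQ$ vanish for the model. On $\mathcal G$, each of these
two expressions equals $g_H$ times an affine function of $(\zeta,\bar\zeta,\vc)$,
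whose coefficients are $\Ordo(1)$ functions of $\vartheta$. The model shows that
these affine functions vanish when $\zeta=\e^{-2\imag\vartheta}$ and $\vc=0$. Hence
both expressions are $\Ordo(M^\delta T)$ on $\mathcal G$. By Lemma
\ref{lem-angle}(a), they are $\Ordo(M^\delta)$ everywhere. Together with the
definition of $E$, this gives
\[
|g-\chi g_H|+|H^*-D\Psi-xQ|+x^2|\bar DQ|\lesssim N^\delta E.
\]
In view of \eqref{eq-rho}, the modulus of \eqref{eq-split} is
$\lesssim\int(|f|+R_+)N^\delta E$. For $a\ge0$, we have
\[
aN^\delta E\le\sqrt\omega\,N^qE^2+\Upsilon(a)/\sqrt\omega,
\]
as one sees by treating $a\le N$ and $a>N$ separately. So by \eqref{eq-small},
\begin{equation}\label{eq-Rbound}
|\langle f,\varkappa g\rangle-\langle R,H^*\rangle|
\lesssim\sqrt\omega\,(I+\varepsilon).
\end{equation}

We insert \eqref{eq-Lbound} and \eqref{eq-Rbound} into \eqref{eq-main}:
\[
\tfrac1q\big(C^q\|F\|_q^q-\|H\|_q^q\big)\ge\tfrac16I-K\sqrt\omega\,(I+\varepsilon).
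\]
Choose $p_0$ so large that all the smallness requirements on $\tau$ are met and
$K\sqrt\omega\le\frac16$. None of these conditions involves $F$ or $\varepsilon$.
The right-hand side is then at least $-\varepsilon/6$. The left-hand side does not
depend on $\varepsilon$, so \eqref{eq-goal} follows. Together with Proposition
\ref{prop-convex} and \eqref{eq-Liu}, this completes the proof.
\end{proof}

\section{On the conjecture of Liu}

\subsection{The remaining exponents}
The identities \eqref{eq-model} hold for all $1<q<2$, so the model is a stationary
point at every such exponent. What we used for large $p$ is that the loss in
\eqref{eq-amgm} dominates all quadratic errors. Near $p=2$ the situation is
different, since every function in $A^2$ is extremal at $p=2$. Our argument does
not decide whether the single boundary singularity remains extremal for all
$p>2$, as Liu's conjecture predicts, or whether another configuration takes over
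below some finite exponent. By Proposition \ref{prop-convex}, the answer is the
same for all convex domains other than the plane.

\begin{thebibliography}{99}

\bibitem{Iw} A. Agazzi, K. Astala, R. Ba\~nuelos, et al., \emph{Sharp higher
integrability theory, Part I: The $L^p$-norm of the Beurling--Ahlfors transform},
arXiv:2609.28311.

\bibitem{CM} L. Carleson, N. G. Makarov, \emph{Some results connected with
Brennan's conjecture}, Ark. Mat. \textbf{32} (1994), 33--62.

\bibitem{Dos} M. Dostani\'c, \emph{Two sided norm estimate of the Bergman
projection on $L^p$ spaces}, Czechoslovak Math. J. \textbf{58} (2008), 569--575.

\bibitem{Dur} P. L. Duren, \emph{Univalent functions}, Springer, New York, 1983.

\bibitem{GH} M. Giaquinta, S. Hildebrandt, \emph{Calculus of variations I},
Springer, Berlin, 1996.

\bibitem{Hed1} H. Hedenmalm, \emph{Bloch functions and asymptotic tail variance},
Adv. Math. \textbf{313} (2017), 947--990.

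\bibitem{Hed2} H. Hedenmalm, \emph{Bloch functions, asymptotic variance, and
geometric zero packing}, Amer. J. Math. \textbf{142} (2020), 267--321.

\bibitem{HV} B. Hollenbeck, I. E. Verbitsky, \emph{Best constants for the Riesz
projection}, J. Funct. Anal. \textbf{175} (2000), 370--392.

\bibitem{Ivr} O. Ivrii, \emph{Quasicircles of dimension $1+k^2$ do not exist},
arXiv:1511.07240.

\bibitem{Liu} C. Liu, \emph{Sharp Forelli--Rudin estimates and the norm of the
Bergman projection}, J. Funct. Anal. \textbf{268} (2015), 255--277.

\bibitem{LPZ} C. Liu, A. Per\"al\"a, L. Zhou, \emph{Two-sided norm estimates for
Bergman-type projections with an asymptotically sharp lower bound}, Rev. Mat.
Iberoam. \textbf{34} (2018), 1427--1441.

\bibitem{SW} E. M. Stein, G. Weiss, \emph{Interpolation of operators with change
of measures}, Trans. Amer. Math. Soc. \textbf{87} (1958), 159--172.

\bibitem{Zhu} K. Zhu, \emph{A sharp norm estimate of the Bergman projection on
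$L^p$ spaces}, Contemp. Math. \textbf{404} (2006), 199--205.

\end{thebibliography}

\end{document}
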